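# The Cohn–Elkies bound is attained by a periodic packing only in dimensions 1, 2, 8 and 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohn and Triantafillou proved that the linear programming bound cannot certify the optimality of the Coxeter–Todd or Barnes–Wall lattice. We prove the same for every periodic packing in every dimension $d\ge5$ other than $8$ and $24$. With known results in the remaining dimensions, this determines all dimensions in which a periodic packing attains the bound. The proof for $d\ge 5$ uses no computer calculation.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $\hat f(y)=\int f(x)e(-\langle x,y\rangle)\,dx$. An *auxiliary function of radius $r$* is a continuous even function $f:\mathbb R^d\to\mathbb R$ such that $f,\hat f\in L^1$, $\hat f\ge0$, $\hat f(0)>0$, and $f(x)\le0$ for $|x|\ge r$. Cohn and Elkies [CE] showed that every sphere packing has center density at most
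$$\mathrm{LP}_d=\inf_f\ (r/2)^d f(0)/\hat f(0).$$
The infimum does not depend on $r$. A packing is *periodic* if its set of centers is a finite union of translates of a lattice.

### Previous results

The bound is sharp for $d=1$, for $d=8$ [V] and $d=24$ [CKMRV], and, by a recent preprint, for $d=2$ [O2]. It is conjectured not to be sharp in any other dimension. Rigorous results on this conjecture have treated one dimension at a time, by computer.

* $\mathrm{LP}_d$ exceeds the best known density for $d=12,16,20,28,32$ (Cohn–Triantafillou [CT]), for $3\le d\le13$ with $d\ne8$ (Li [L]), and for $d=36$ (Jumagulov [J]).
* Comparing dual bounds with the packing bounds of Cohn, de Laat and Salmon [CLS] shows that no packing attains $\mathrm{LP}_d$ for $d=3,4,5$ [L], $d=6$ [CDV], $d=10,11$ [H], and $d=12,16$ [CT].

Afkhami-Jeddi et al. [A] gave a numerical argument, using implied kissing numbers, against further sharp cases below dimension 180. The exponential rate of $\mathrm{LP}_d$ was determined in [O1], but this does not decide whether the bound is attained. To my knowledge, no earlier theorem excludes even lattice packings in infinitely many dimensions.

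### New results

**Theorem 1.** *If $d\ge5$ and $d\notin\{8,24\}$, then every periodic packing in $\mathbb R^d$ has center density strictly less than $\mathrm{LP}_d$.*

The results quoted above for $d\le4$ and $d=8,24$ then give the full classification.

**Corollary.** *Some periodic packing attains $\mathrm{LP}_d$ if and only if $d\in\{1,2,8,24\}$.*

In particular, in every other dimension $\mathrm{LP}_d$ is strictly larger than the optimal lattice center density. Theorem 1 is qualitative. It does not improve the numerical ratios in [CT], and it does not exclude an aperiodic packing attaining the bound. It proves the non-sharpness conjecture in each dimension $d\ge5$, $d\neq 8,24$, that has a periodic optimal packing.

An even unimodular lattice has $8\mid d$ and minimal squared length at most $2\lfloor d/24\rfloor+2$ [MOS]. So Theorem 1 follows from the next two theorems.

**Theorem 2.** *If $d\ge5$ and a periodic packing attains $\mathrm{LP}_d$, then its set of centers is similar to an even unimodular lattice.*

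**Theorem 3.** *If $8\mid d$ and $d\notin\{8,24\}$, then $\mathrm{LP}_d>\big((\lfloor d/24\rfloor+1)/2\big)^{d/2}$.*

Both rest on a Fourier uniqueness theorem for double zeros at the critical spacing (§3). The main arithmetic ingredient is a sharp inequality between the gaps in the squared distances of a periodic set and the gaps in its squared frequencies (Proposition 10).

### Quoted tools

A *gap* of a discrete subset of $\mathbb R$ is an interval between consecutive elements, or its length. Besides textbook analysis and modular forms, we use the following.

**(A)** (Götze [G].) If a positive definite form in $d\ge5$ variables is not proportional to a rational form, then the gaps between its values on $\mathbb Z^d$ tend to $0$.

**(B)** (See [CO, Theorem 4.9].) Let $\Lambda$ be a lattice in a positive definite rational quadratic space $V$ of dimension at least $5$, and let $u\in V$. Every sufficiently large rational number represented by $u+\Lambda\otimes\mathbb Z_p$ for all primes $p$ is represented by $u+\Lambda$.

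**(C)** (Logvinenko–Sereda; see [HJ].) Suppose $B\subset\mathbb R$ meets every interval of some fixed length in measure at least $\delta>0$, and $J$ is a bounded interval. Then $\|g\|_2^2\le C\big(\int_B|g|^2+\int_{\mathbb R\setminus J}|\hat g|^2\big)$ for all $g\in L^2(\mathbb R)$.

**(D)** (See [B, Chapter 8].) If $z_j>0$ and $z_j/j\to2$, then $\Pi(z)=\prod_j(1-z^2/z_j^2)^2$ satisfies $\log|\Pi(te^{i\theta})|=(\pi|\sin\theta|+o(1))t$ as $t\to\infty$ for $\theta\notin\pi\mathbb Z$. Also $|\Pi(t)|\le e^{o(t)}$.

Throughout, $d\ge5$ and $k=d/2$. For radial $f$ we write
$$f(x)=F(|x|^2),\qquad \hat f(y)=\tilde F(|y|^2).$$
If $f,\hat f\in L^1$, then $F,\tilde F\in C^2(0,\infty)$. Indeed, the Fourier transform of the unit sphere and its derivatives are $O(|x|^{-(d-1)/2})$, and $(d-1)/2\ge2$. So the radial inversion formula can be differentiated twice away from the origin.

## 2. Optimal functions

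The first lemma is a standard compactness argument; compare [CG].

**Lemma 4.** *For every $r>0$, some radial auxiliary function of radius $r$ attains $\mathrm{LP}_d$.*

*Proof.* Put $\rho=(2/r)^d\,\mathrm{LP}_d$. Take radial auxiliary functions $f_n$ of radius $r$ with $f_n(0)=1$ and $\hat f_n(0)\to1/\rho$. Then $\|\hat f_n\|_1=1$, $|f_n|\le1$, and $\|f_n\|_1\le2\operatorname{vol}B_r$.

A subsequence therefore converges weakly in $L^2$ to a radial function $f$. The sign conditions and the upper bounds on the $L^1$ norms pass to the limit. Thus $f$ and $\hat f$ are continuous, and $f(0)=\int\hat f\le1$. For $R\ge r$ we have $\int_{B_R}f=\lim\int_{B_R}f_n\ge1/\rho$. Hence $\hat f(0)\ge1/\rho$. ∎

**Lemma 5.** *Let $f$ be a radial auxiliary function of radius $r$ with $f(0)=\rho\hat f(0)$. Suppose $\mu=\delta_0+\nu$ and $\hat\mu=\rho\delta_0+\tilde\nu$, where $\nu,\tilde\nu$ are positive tempered measures and $\nu$ is supported in $|x|\ge r$. Then $f=0$ on $\operatorname{supp}\nu$, $\hat f=0$ on $\operatorname{supp}\tilde\nu$, and*
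$$\int(1+|x|^2)(|f|+|\hat f|)\,dx<\infty.\tag{1}$$

*Proof.* Let $g$ be continuous, even and integrable, with $g\le0$ outside a ball and $\hat g\ge0$. We claim that
$$\int g\,d\mu\ge\int\hat g\,d\hat\mu.\tag{2}$$
Take a smooth compactly supported approximate identity $\varphi_\varepsilon\ge0$ with $\hat\varphi_\varepsilon\ge0$. The function $\mu*\varphi_\varepsilon$ is the Fourier transform of the finite measure $\hat\varphi_\varepsilon\hat\mu$. So $\int g*\varphi_\varepsilon\,d\mu=\int\hat g\hat\varphi_\varepsilon\,d\hat\mu$ by Fubini's theorem. Let $\varepsilon\to0$. On the left use uniform convergence on a large ball and Fatou's lemma outside it. On the right use Fatou's lemma. This proves (2).

Taking $g=f$ gives the vanishing statements.

Taking $g=f(x)(1+\cos2\pi\langle x,h\rangle)$ gives $2f(0)\ge\rho(\hat f(0)+\hat f(h))$, so $\hat f(h)\le\hat f(0)$. Consequently
$$\int_{|x|\ge r}|f(x)|(1-\cos2\pi\langle x,h\rangle)\,dx\le\int_{|x|<r}f(x)(1-\cos2\pi\langle x,h\rangle)\,dx=O(|h|^2).$$

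Finally take $g=f+\frac12(f(\cdot+h)+f(\cdot-h))$ with $|h|\le r/2$. Then $g\le0$ for $|x|\ge2r$. On the rest of $\operatorname{supp}\nu$ we have $g=O(|h|^2)$, because $f$ vanishes there and is $C^2$ away from $0$. So (2) gives
$$\int\hat f(y)(1-\cos2\pi\langle y,h\rangle)\,dy=f(0)-f(h)\le\int g\,d\nu\le C|h|^2.$$
Divide the last two displays by $|h|^2$ and let $h\to0$ along each coordinate axis. Fatou's lemma gives (1). ∎

By the sign conditions, every zero of $F$ or $\tilde F$ in $(r^2,\infty)$ is a *double zero*, meaning that the derivative also vanishes.

## 3. Fourier uniqueness with double zeros

**Theorem 6.** *Let $f$ be a continuous radial function on $\mathbb R^d$, $d\ge5$, satisfying (1). Suppose $F$ and $\tilde F$ have double zeros on infinite, locally finite sets $Z,\tilde Z\subset[1,\infty)$ respectively. Assume:*

1. *all gaps of $Z$ and $\tilde Z$ are at most $2$;*
2. *for some $\delta,L>0$, the gaps of $Z$ of length at most $2-\delta$ cover measure at least $\delta$ in $[s,s+L]$ for all large $s$.*

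*Then $f=0$.*

Viazovska's function [V] has double zeros at all large even integers on both sides, so condition 2 cannot be dropped. The plan of using a Wirtinger inequality to get Gaussian decay, and then applying Phragmén–Lindelöf, is due to Kulikov, Nazarov and Sodin [KNS], who treat simple zeros.

For a function $H$ on $\mathbb R$ put $H^\flat(x)=\int H(t)e^{\pi ixt}dt$, so that $\|H^\flat\|_2^2=2\|H\|_2^2$.

**Lemma 7.** *Let $Y\subset\mathbb R$ be locally finite and unbounded in both directions, with gaps at most $2$. Let $H\in W^{2,2}(\mathbb R)$ have double zeros on $Y$. On each gap $J$,*
$$\int_J|H''|^2\ge(2\pi/|J|)^2\int_J|H'|^2\ge\pi^2\int_J|H'|^2.\tag{3}$$
*For every $0<\sigma<1$ there is a constant $C$, independent of $H$, such that*
$$\|H^\flat\|_2\le C\|x^2H^\flat\|_{L^2(|x|\ge\sigma)}.\tag{4}$$
*If the union $B$ of the gaps of length at most $2-\delta$ is as in (C), then (4) also holds for some $\sigma>1$.*

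*Proof.* The function $H'$ has mean zero on $J$ and equal values at the endpoints. So (3) is Wirtinger's inequality for periodic functions. Also $\int_J|H'|^2\ge(\pi/2)^2\int_J|H|^2$.

Put
$$N=\int x^4|H^\flat|^2,\qquad N_\sigma=\int_{|x|\ge\sigma}x^4|H^\flat|^2,\qquad D=\int(x^4-x^2)|H^\flat|^2.$$
Summing over the gaps gives $\|H^\flat\|_2^2\le4N$ and $D\ge0$. Since $x^2\ge\sigma^{-2}x^4$ for $|x|\le\sigma$, we have, for every $\sigma>0$,
$$D\le(1-\sigma^{-2})N+\sigma^{-2}N_\sigma.$$
For $\sigma<1$ this proves (4).

Under the extra hypothesis, (3) gives $D\ge c\int_B|H''|^2$ with $c>0$. By (C), $N\le C(D+N_2)$. Choose $\sigma\in(1,2)$ with $C(1-\sigma^{-2})\le1/2$. Then $N\le4CN_\sigma$. ∎

### Proof of Theorem 6

For $\tau=x+iy$ with $y\ge0$, define
$$\psi(\tau)=\int_0^\infty F(t)t^{k-1}e^{\pi i\tau t}\,dt,$$
and define $\tilde\psi$ from $\tilde F$ in the same way. Put $\tau'=-1/\tau$. The Fourier transform of a Gaussian gives
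$$\psi(\tau)=(\tau/i)^{-k}\tilde\psi(\tau').\tag{5}$$
Differentiating $n$ times, we obtain for $y>0$
$$|\psi^{(n)}(\tau)|\le\sum_{j=0}^n\binom nj\frac{\Gamma(k+n)}{\Gamma(k+j)}|\tau'|^{k+n+j}|\tilde\psi^{(j)}(\tau')|.\tag{6}$$
The same holds with $\psi$ and $\tilde\psi$ exchanged.

We have $\psi^{(n)}(\cdot+iy)=(\pi i)^nH_{n,y}^\flat$, where
$$H_{n,y}(t)=F(t)t^{k-1+n}e^{-\pi yt}1_{t>0}.$$
Thus $\|\psi^{(n)}(\cdot+iy)\|_2$ is nonincreasing in $y$. As $y\downarrow0$ it tends to
$$A_n=\sqrt2\,\pi^n\|F(t)t^{k-1+n}\|_{L^2(0,\infty)}\in[0,\infty].$$
Define $\tilde A_n$ likewise. By (1), the functions $\psi,\tilde\psi$ and their first derivatives are bounded. By (6) they are $O(|\tau|^{-k})$ at infinity. So $A_0,A_1,\tilde A_0,\tilde A_1$ are finite.

Extend $Z$ to the left in steps of $1$. Fix a smooth function $\chi$ that vanishes for $t\le\min Z$ and equals $1$ for large $t$. Then $\chi H_{n,y}$ has double zeros on the extended set. By (1), $f\in C^2(\mathbb R^d)$, so $F'=O(1)$ and $F''=O(1/t)$ near $0$. Hence $\|(1-\chi)H_{n,y}\|_{W^{2,2}}\le C^n$ for $n\ge2$ and $0\le y\le1$.

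Lemma 7 now gives a fixed $\sigma>1$ such that
$$\|\psi^{(n)}(\cdot+iy)\|_2\le C\|x^2\psi^{(n)}(x+iy)\|_{L^2(|x|\ge\sigma)}+C^n.\tag{7}$$
This holds for $n\ge2$ and $0<y\le1$, and also for $y=0$ if $A_n<\infty$. The constant is independent of $n$ and $y$. (If the right side is finite, then $H_{n,y}\in W^{2,2}$, so the lemma applies.) The same inequality holds for $\tilde\psi$, with any fixed $\tilde\sigma\in(0,1)$ in place of $\sigma$.

**Step 1: all $A_n$ and $\tilde A_n$ are finite.**

Fix $n\ge2$ and assume finiteness for smaller indices. In this step constants may depend on $n$, but not on $\varepsilon\in(0,1]$. Put
$$u=\psi^{(n)},\qquad \tilde u=\tilde\psi^{(n)},\qquad U=|u|^2+|\tilde u|^2,$$
$$S_\varepsilon=\{0<y<\varepsilon\},\qquad d\omega=y\,dx\,dy,\qquad I^2=\int_{S_\varepsilon}U\,d\omega.$$
Both $yte^{-\pi yt}$ and $\int_0^\infty t^2e^{-2\pi yt}y\,dy$ are bounded. So Plancherel's theorem and the induction hypothesis give
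$$I<\infty,\qquad y^2\int U(x+iy)\,dx\le C.\tag{8}$$
We will show that $I\le C\varepsilon$.

By (6), $|u(\tau)|\le|\tau'|^{k+2n}|\tilde u(\tau')|+R(\tau)$, where $R$ is the sum of the terms with $j<n$. We claim that
$$\int_{S_\varepsilon\cap\{|\tau|\ge1/2\}}|\tau|^4R^2\,d\omega\le C\varepsilon^2.\tag{9}$$
The term $j=0$ is $O(|\tau|^{-k-n})$ and can be integrated directly. For $1\le j<n$, change variables to $\tau'$. We have $d\omega(\tau)=|\tau'|^{-6}d\omega(\tau')$, and $\tau'\in S_{4\varepsilon}$ with $|\tau'|\le2$. The resulting weight $|\tau'|^{2(k+n+j)-10}$ is bounded, so the term contributes $O(\varepsilon^2\tilde A_j^2)$. This proves (9).

Consequently, for measurable $\Omega\subset S_\varepsilon\cap\{|\tau|\ge1/2\}$ with image $\Omega'$ under $\tau\mapsto\tau'$,
$$\int_\Omega|\tau|^4|u|^2d\omega\le2\int_{\Omega'}|\tau|^{2k+4n-10}|\tilde u|^2d\omega+C\varepsilon^2.\tag{10}$$
The same holds with $u$ and $\tilde u$ exchanged. Note that $2k+4n-10\ge3$. In particular $\int_{S_\varepsilon}|\tau|^4U\,d\omega<\infty$, so $H_{n,y}\in W^{2,2}$ for almost every $y\in(0,1)$, and likewise for $\tilde F$.

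Apply (3) to $H_{n,y}$ on all gaps of $Z$. The interval $[0,\min Z]$ contributes a bounded amount, so $\int(x^4-x^2)|u|^2dx\ge-C$. The same holds for $\tilde u$. Let
$$P(\tau)=|\tau|^4-|\tau|^2\ge x^4-x^2-y^2.$$
By (8), $\int PU\,dx\ge-C$ for almost every $y\in(0,1)$. Let $S^+$ and $S^-$ be the parts of $S_\varepsilon$ where $|\tau|>1$ and $|\tau|<1$. Integrating in $y$ gives
$$\int_{S^-}|P|U\,d\omega\le\int_{S^+}PU\,d\omega+C\varepsilon^2.\tag{11}$$

Inversion maps $S^+$ into $S^-$, and $P(\tau)=|\tau'|^{-6}|P(\tau')|$ on $S^+$. By (9) and Minkowski's inequality,
$$\Big(\int_{S^+}PU\,d\omega\Big)^{1/2}\le\Big(\int_{S^-}|\tau|^{2k+4n-12}|P|U\,d\omega\Big)^{1/2}+C\varepsilon.$$
Here $2k+4n-12\ge1$, and $|P|\le1$ on $S^-$. Square this inequality and use (11). With $\Xi=\varepsilon(I+\varepsilon)$, we get
$$\int_{S^-}(1-|\tau|)\,|\tau|^2(1-|\tau|^2)\,U\,d\omega\le C\Xi.\tag{12}$$

Now use (10) with $\Omega=S_\varepsilon\cap\{|\tau|\ge\sigma\}$. Since $\sigma>1$, its right side is at most $C\Xi$ by (12). Then (7) gives
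$$\int_{S_\varepsilon}|u|^2d\omega\le C\Xi.$$
By monotonicity in $y$, the integral over $S_{4\varepsilon}$ is at most $16$ times this one. The exchanged form of (10) therefore gives
$$\int_{S_\varepsilon\cap\{|\tau|\ge1/2\}}|\tau|^4|\tilde u|^2d\omega\le C\Xi.$$
By (7) for $\tilde\psi$ with $\tilde\sigma=1/2$, we obtain $\int_{S_\varepsilon}|\tilde u|^2d\omega\le C\Xi$.

Thus $I^2\le C\varepsilon(I+\varepsilon)$, and so $I\le C\varepsilon$. Since $I^2\ge\frac12\varepsilon^2\int U(x+i\varepsilon)\,dx$, both $A_n$ and $\tilde A_n$ are finite.

**Step 2: Gaussian decay.**

By Step 1, $\psi$ and $\tilde\psi$ are smooth up to the real axis. Fix $\tilde\sigma\in(1/\sigma,1)$. Insert (6) into (7) at $y=0$ and substitute $x'=-1/x$. For $n\ge2$ this gives
$$A_n\le C\sum_{j=0}^n\binom nj\frac{\Gamma(k+n)}{\Gamma(k+j)}\sigma^{-n-j}\tilde A_j+C^n,$$
with $C$ independent of $n$. The symmetric inequality holds with $\tilde\sigma$. Put
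$$\kappa=\sqrt{\sigma\tilde\sigma}>1,\qquad\lambda=\sqrt{\sigma/\tilde\sigma},\qquad B_n=\frac{\lambda^nA_n+\lambda^{-n}\tilde A_n}{K^n\,\Gamma(k+n)}.$$
If $K$ is large enough, adding the two inequalities yields
$$B_n\le C\Big(\frac1{\kappa K}+\frac1{\kappa^2}\Big)^n\max_{j\le n}B_j+1,$$
and the number in parentheses is less than $1$. So $(B_n)$ is bounded, and $A_n+\tilde A_n\le C^{n+1}n!$. Summing the exponential series and using Cauchy–Schwarz, we find that
$$b:=\sup\Big\{c:\int(|f|+|\hat f|)e^{\pi c|x|^2}dx<\infty\Big\}>0.$$

**Step 3: $f=0$.**

Let $0<c<\min(b,1)$. By Fourier inversion, $F$ is entire and
$$|F(z)|\le Ce^{\pi(\operatorname{Im}\sqrt z)^2/c}=Ce^{\pi(|z|-\operatorname{Re}z)/(2c)}.$$
Choose $z_j\in Z\cap[2j,2j+2)$ for all large $j$, and form $\Pi$ as in (D).

The quotient $F/\Pi$ is holomorphic of order at most $1$ in $\operatorname{Re}z\ge0$. To see this, write $\Pi(z)=\Pi_+(z)\Pi_+(-z)$ with $\Pi_+(z)=\prod(1-z/z_j)^2e^{2z/z_j}$. Then $F/\Pi_+$ is entire of order at most $1$, and $\log|\Pi_+(-z)|\ge-C|z|\log(2+|z|)$ in that half-plane.

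Choose $\theta\in(0,\pi/2)$ with $\tan(\theta/2)=c$. On the rays $\arg z=\pm\theta$,
$$\log|F/\Pi|\le\pi\Big(\frac{1-\cos\theta}{2c}-\sin\theta+o(1)\Big)|z|=-\pi\Big(\frac c{1-c^2}+o(1)\Big)\operatorname{Re}z.$$
Phragmén–Lindelöf in this sector and (D) give $F(t)=O(e^{-\pi at})$ on $(0,\infty)$ for every $a<c/(1-c^2)$. The same holds for $\tilde F$.

If $b<1$, letting $c\uparrow b$ gives $b\ge b/(1-b^2)$, which is false. So we may let $c\uparrow1$ and take $a>1$. Hardy's uncertainty principle gives $f=0$. ∎

## 4. Proof of Theorem 2

Let $X=\bigsqcup_{j=1}^N(x_j+\Lambda)$, with $x_1=0$, be the set of centers of a packing by balls of diameter $r$. Let $\rho=N/\operatorname{covol}\Lambda$ and $S(y)=\sum_je(\langle x_j,y\rangle)$. By Poisson summation,
$$\mu=\frac1N\sum_{i,j}\sum_{\lambda\in\Lambda}\delta_{x_i-x_j+\lambda}\qquad\text{satisfies}\qquad\hat\mu=\frac\rho{N^2}\sum_{y\in\Lambda^*}|S(y)|^2\delta_y.$$
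Let $T$ and $\tilde T$ be the sets of squared lengths of vectors in $\operatorname{supp}\mu$ and $\operatorname{supp}\hat\mu$. Rescaling $X$ replaces $(T,\tilde T)$ by $(cT,c^{-1}\tilde T)$.

Suppose that $\rho(r/2)^d=\mathrm{LP}_d$. Lemmas 4 and 5 give a nonzero radial $f$ satisfying (1), such that $F$ and $\tilde F$ have double zeros at all large elements of $T$ and $\tilde T$ respectively. Hence:

> **(∗)** No rescaling of $X$ makes tails of $T$ and $\tilde T$, in either order, satisfy conditions 1 and 2 of Theorem 6.

### 4.1. Reduction to the rational case

**Lemma 8.** *The support of $\hat\mu$ contains $n\Lambda^*$ for some $n\ge1$.*

*Proof.* We reduce modulo a prime, as in Skolem's method. The subring of $\mathbb C$ generated by $1/N$ and the units $e(\langle x_j,y\rangle)$, $y\in\Lambda^*$, is finitely generated. It therefore has a finite residue field $\mathbb F_q$. For $y\in(q-1)\Lambda^*$, the image of $S(y)$ in $\mathbb F_q$ is $N\ne0$. ∎

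The next lemma is a routine case of the Davenport–Heilbronn method, as refined by Bentkus–Götze and Freeman. We include a proof for completeness.

**Lemma 9.** *Let $a_1,\dots,a_5>0$ and $u_1,\dots,u_5\in\mathbb R$, with $u_1$ irrational. The gaps between the values of $p(m)=\sum a_i(m_i+u_i)^2$ on $\mathbb Z^5$ tend to $0$.*

*Proof.* Put $\vartheta(z;u)=\sum_{m\in\mathbb Z}e^{\pi iz(m+u)^2}$ for $z=x+iy$ with $0<y\le1$. Choose a reduced fraction $b/q$ with $q\le y^{-1/2}$ and $|x-b/q|\le\sqrt y/q$. The theta transformation law gives the standard bound
$$|\vartheta(z;u)|\le C(q|z-b/q|)^{-1/2},$$
uniformly in $u$. It has two consequences.

(a) For fixed $s>4$, the integral of $|\vartheta(x+iy;u)|^s$ over any unit interval is $O\big(y^{1-s/2}\sum_q q^{1-s/2}\big)=O(y^{1-s/2})$.

(b) Let $u$ be irrational and $K,\eta>0$. If $L$ is large and then $y$ is small, we have $|\vartheta(z;u)|\le\eta y^{-1/2}$ for $Ly\le|x|\le K$.

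To prove (b), note that its failure forces $q=O_\eta(1)$ and $|x-b/q|=O_\eta(y)$. For large $L$, the fraction $b/q$ then lies in a fixed finite set of nonzero rationals. On each class of $m$ modulo $2q$, the terms $e^{\pi i(b/q)(m+u)^2}$ form a geometric progression with ratio $e(2bu)\ne1$. The remaining factor $e^{\pi i(z-b/q)(m+u)^2}$ has bounded total variation. Partial summation gives $\vartheta=O(1)$, a contradiction for small $y$.

Now let $h\ge0$ be a nonzero smooth function supported in $[-\varepsilon,\varepsilon]$. Write $h(s)=\int g(x)e^{\pi ixs}dx$, with $g$ Schwartz and $g(0)>0$. For $y=1/t$,
$$\sum_mh(p(m)-t)e^{-\pi yp(m)}=\int g(x)e^{-\pi ixt}\prod_{j=1}^5\vartheta(a_jz;u_j)\,dx.$$
We split the integral into three ranges.

* By (a) and Hölder's inequality, the range $|x|>K$ contributes $O(y^{-3/2}/K)$.
* On $Ly\le|x|\le K$, apply (b) to the square root of the first factor, and (a) with $s=9/2$ to the rest. The contribution is $O(\eta^{1/2}y^{-3/2})$.
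* On $|x|\le Ly$ we have $\vartheta(a_jz;u_j)\sim(a_jz/i)^{-1/2}$. The contribution is
$$y^{-3/2}\Big(g(0)\prod a_j^{-1/2}\int_{-L}^Le^{-\pi is}(1-is)^{-5/2}ds+o(1)\Big).$$

As $L\to\infty$, the last integral tends to $2\pi^{5/2}e^{-\pi}/\Gamma(5/2)>0$. Take $K$ large, $\eta$ small, and then $L$ large. The sum is then positive for all large $t$. ∎

Suppose $\Lambda$ is not similar to a lattice with rational Gram matrix. Then neither is $\Lambda^*$. By (A) and Lemma 8, the gaps of both $T$ and $\tilde T$ tend to $0$, contradicting (∗). So we may rescale to make $V=\mathbb Q\Lambda$ a rational quadratic space.

Suppose next that some $x_j\notin V$. Then $x_j$ has an irrational coordinate in an orthogonal basis of $V$ chosen inside $\Lambda$. By Lemma 9, the gaps of $T$ tend to $0$. By Lemma 8, $\tilde T$ contains the squared lengths of a rational lattice of rank at least $5$. These have bounded gaps, by the consequence of (B) explained in §4.2. Rescaling so that the gaps of $\tilde T$ are at most $2$ again contradicts (∗).

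Therefore $X\subset V$.

### 4.2. The gap inequality

This subsection applies to any periodic set $X\subset V$. Let $\mathbb A$ be the finite adeles of $\mathbb Q$, let $V_{\mathbb A}=V\otimes\mathbb A$, and put $Q(u)=\langle u,u\rangle$. Extend $e$ from $\mathbb Q$ to $\mathbb A$ using $\mathbb A/\hat{\mathbb Z}=\mathbb Q/\mathbb Z$.

The function $u\mapsto\mu(\{u\})$ on $V$ is supported in a lattice and is $\Lambda$-periodic. So it extends to a locally constant, compactly supported function $\Phi\ge0$ on $V_{\mathbb A}$.

Poisson summation for lattice cosets shows that the real Fourier transform of $\sum_{u\in V}\Phi(u)\delta_u$ is a positive multiple of $\sum_{y\in V}\hat\Phi(y)\delta_y$, where $\hat\Phi$ is the adelic Fourier transform. This holds for any locally constant, compactly supported function, in any dimension. In our case it shows that $\hat\Phi\ge0$ is a multiple of the extension of $y\mapsto\hat\mu(\{y\})$.

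Define
$$T^*=\mathbb Q\cap Q(\operatorname{supp}\Phi),\qquad\tilde T^*=\mathbb Q\cap Q(\operatorname{supp}\hat\Phi).$$
Since $d\ge5$, the form $Q$ is isotropic over every $\mathbb Q_p$. It is a submersion away from $0$, and every neighborhood of $0$ contains a nonzero isotropic vector. So $Q$ is an open map on $V\otimes\mathbb Q_p$. Also $Q(\Lambda\otimes\mathbb Z_p)=\mathbb Z_p$ for almost all $p$.

It follows that $Q(\operatorname{supp}\Phi)$ and $Q(\operatorname{supp}\hat\Phi)$ are compact open subsets of $\mathbb A$. Hence $T^*$ and $\tilde T^*$ are periodic discrete subsets of $\mathbb R$. They contain $T$ and $\tilde T$ respectively, and by (B) they agree with them from some point on.

**Proposition 10.** *The largest gaps $\gamma$ of $T^*$ and $\tilde\gamma$ of $\tilde T^*$ satisfy $\gamma\tilde\gamma\le4$.*

*Proof.* We first recall a classical fact. *If $\eta$ is a nonzero positive periodic measure on $\mathbb R$ with discrete support, and $\hat\eta$ is supported in $\{0\}\cup\{|x|\ge A\}$, then the gaps of $\operatorname{supp}\eta$ are at most $1/A$.*

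To prove it, scale to $A=1$ and let $h(t)=\sin^2(\pi t)/(t(t-1))$. This function is integrable and is nonnegative outside $(0,1)$. Its Fourier transform vanishes at $0$ and on $|x|\ge1$. So $\int h(t-a)\,d\eta(t)=0$ for every $a$. If some gap exceeded $1$, this would force $\operatorname{supp}\eta\subset a+\mathbb Z$ for all $a$ in an interval, which is impossible.

We construct such a measure on $T^*$ by restricting $\Phi$ to a line in an isotropic direction, along which $Q$ is linear.

For each $p$ choose a primitive isotropic vector $v_p\in\Lambda\otimes\mathbb Z_p$, and let $v=(v_p)$. For $a\in\mathbb A$ put $\|a\|=\prod_p|a_p|_p$. This is positive exactly when $a$ is invertible, and $\|x\|=1/|x|$ for $x\in\mathbb Q^\times$.

The sets $\langle\operatorname{supp}\Phi,v\rangle$ and $\langle\operatorname{supp}\hat\Phi,v\rangle$ are finite unions of products of balls, with almost all factors equal to $\mathbb Z_p$. Hence the maxima
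$$\alpha=\max_{u\in\operatorname{supp}\Phi}\|\langle u,v\rangle\|,\qquad\beta=\max_{y\in\operatorname{supp}\hat\Phi}\|\langle y,v\rangle\|$$
exist and are positive.

Choose $u$ attaining $\alpha$, and put $b=2\langle u,v\rangle$. Then $b$ is invertible and $\|b\|=\alpha/2$. Define
$$\xi(t)=\Phi\big(u+b^{-1}(t-Q(u))v\big),\qquad t\in\mathbb A.$$
This function is nonnegative, nonzero, locally constant and compactly supported. Since $Q(v)=0$, the vector at which $\Phi$ is evaluated has $Q$-value $t$. Thus
$$\eta=\sum_{t\in\mathbb Q}\xi(t)\delta_t$$
is a positive periodic measure supported on $T^*$. It is nonzero because $\mathbb Q$ is dense in $\mathbb A$.

Fourier inversion for $\Phi$ expresses $\xi$ as an integral of the characters $t\mapsto e(tb^{-1}\langle y,v\rangle)$, with $y\in\operatorname{supp}\hat\Phi$. So $\hat\xi$ is supported in the compact set $b^{-1}\langle\operatorname{supp}\hat\Phi,v\rangle$, on which $\|\cdot\|\le2\beta/\alpha$. Every nonzero *rational* $x$ in this set has $|x|=1/\|x\|\ge\alpha/(2\beta)$.

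Since $\hat\eta$ is a multiple of $\sum_{x\in\mathbb Q}\hat\xi(x)\delta_x$, the fact above gives $\gamma\le2\beta/\alpha$. Exchanging $\Phi$ and $\hat\Phi$, with the same $v$, gives $\tilde\gamma\le2\alpha/\beta$. ∎

### 4.3. Conclusion

Rescale so that $\gamma=2$. Then $\tilde\gamma\le2$. A gap shorter than $2$ in either $T^*$ or $\tilde T^*$ would recur periodically and contradict (∗). Both sets contain $0$, so $T^*=\tilde T^*=2\mathbb Z$. In particular $T,\tilde T\subset2\mathbb Z$.

Let $M$ be the lattice generated by $X$. Since $0\in X$ and $T\subset2\mathbb Z$, polarization shows that $M$ is even. We have $S=N$ on $M^*$, so $M^*\subset\operatorname{supp}\hat\mu$, and $M^*$ is even too. Thus $M=M^*$.

The set $\operatorname{supp}\hat\mu$ is invariant under $M^*=M$ and has only even squared lengths. By polarization it is contained in $M^*$. Thus $S$ vanishes on $\Lambda^*\setminus M^*$, and Poisson summation shows that $\sum_{x\in X}\delta_x$ is $M$-invariant. Hence $X=M$. ∎

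## 5. Proof of Theorem 3

Let $d=8s$ with $s\ne1,3$. Then $k=4s$, and $m=\lfloor s/3\rfloor$ satisfies
$$s\ge2m+2.\tag{13}$$
This inequality fails exactly for $s=1$ and $s=3$, which is why dimensions $8$ and $24$ are exceptional in the proof.

Define $r$ by $\mathrm{LP}_d=(r/2)^d$. By Lemma 4 there is a radial auxiliary function $f$ of radius $r$ with $f(0)=\hat f(0)$. We must show that $r^2>2m+2$.

### 5.1. The case $d\ge240$

We use an explicit half-plane version of the harmonic majorization argument of [O1]. The passage to a $(-1)$-eigenfunction is from [CE, CG].

Let $g=\hat f-f$. Then $\hat g=-g$, $\int g=0$, and $g\ge0$ for $|x|\ge r$. Also $g\ne0$, since otherwise $f=\hat f$ would have compact support. At least half of the $L^1$ mass of $g$ therefore lies in $B_r$.

Let $h(t)$ be the multiple of $(\tilde F(t)-F(t))t^{k-1}$ with $\int_0^\infty|h|=1$, and let $\psi(\tau)=\int_0^\infty h(t)e^{\pi i\tau t}dt$. Then $|\psi|\le1$ on the closed upper half-plane. By (5), on the real axis $|\psi|\le w^k$, where $w(x)=\min(1,1/|x|)$.

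Let $p(x)=1/(\pi(1+x^2))$ and $W=\exp(p*\log w)$. Harmonic majorization gives $|\psi(x+i)|\le W(x)^k$. Both $p$ and $\log w$ are even and nonincreasing on $(0,\infty)$, so
$$W(x)\le W(0)=e^{-2G/\pi},\qquad G=\int_1^\infty\frac{\log x}{1+x^2}\,dx=0.91596\ldots,$$
where $G$ is Catalan's constant. By Jensen's inequality, $\int W^2\le\int w^2=4$. Cauchy–Schwarz and Plancherel now give
$$\frac14\le\Big(\int_0^{r^2}|h|\Big)^2\le\frac{e^{2\pi r^2}}{2\pi}\cdot\frac12\int|\psi(x+i)|^2dx\le\frac1\pi e^{2\pi r^2-2G(d-2)/\pi}.$$
Therefore
$$r^2\ge\frac{G(d-2)}{\pi^2}-\frac{\log(4/\pi)}{2\pi}>0.0928(d-2)-0.04.$$
For $d\ge240$ this exceeds $d/12+2\ge2m+2$.

### 5.2. The case $d\le232$

Let $q=e^{2\pi i\tau}$, and let $E_k=1+A\sum\sigma_{k-1}(n)q^n$ be the Eisenstein series. Here $A>0$ because $4\mid k$. Let
$$\mathcal E=1+\sum_{n>m}a_nq^n$$
be the extremal modular form of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$.

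**Lemma 11.** *If $k=8$ or $16\le k\le116$, then $a_n\ge\frac12An^{k-1}$ for all $n>m$.*

*Proof.* For $k=8$ we have $\mathcal E=E_8$. Otherwise $1\le m\le9$. Put
$$\phi_i=\Delta^iE_4^{k/4-3i}=\sum_{n\ge i}b_{i,n}q^n,\qquad 1\le i\le m.$$
Then $\mathcal E=E_k-\sum_{i=1}^mc_i\phi_i$, where
$$c_n=A\sigma_{k-1}(n)-\sum_{i<n}c_ib_{i,n}.$$

*Bound for $c_n$.* On $|q|=10^{-4}$, both $|E_4|$ and $|\Delta/q|$ are at most $1.025$. Since $1.025^{29}<2.1$, Cauchy's estimate gives $|b_{i,n}|\le2.1\cdot10^{4(n-i)}$. For $i<n\le m$ we have $(i/n)^{k-1}\le e^{-11(n-i)}$, because $k-1\ge11n$. Moreover $10^4e^{-11}<0.17$, $\sigma_{k-1}(n)\le1.01n^{k-1}$, and
$$1.01+2\cdot2.1\sum_{l\ge1}0.17^l<2.$$
By induction, $|c_n|\le2An^{k-1}$ for $n\le m$.

*Bound for $b_{i,n}$.* On the standard fundamental domain, $|q|\le e^{-\pi\sqrt3}<0.00434$. There $|E_4|\le2.09$ and $|\Delta/q|\le1.12$. Put $K_i=1.12^i\,2.09^{k/4-3i}$. The invariant function $y^{k/2}|\phi_i|$ is then bounded everywhere by
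$$K_i\max_{y>0}y^{k/2}(e^{-2\pi y})^i=K_i\Big(\frac{k}{4\pi e\cdot i}\Big)^{k/2}.$$
Computing the $n$th Fourier coefficient at height $y=k/(4\pi n)$ gives $|b_{i,n}|\le K_i(n/i)^{k/2}$.

*Conclusion.* We have $(1+1/m)^{k/2-1}\ge86$. Indeed, it is at least $2^7$ for $m=1$, and at least $(9/4)^{11/2}$ for $m\ge2$. For $n>m$ and $i=m-l$, Bernoulli's inequality gives $i/n\le(m/(m+1))^{l+1}$. Hence
$$\frac{\sum_i|c_ib_{i,n}|}{An^{k-1}}\le2\sum_iK_i(i/n)^{k/2-1}\le2\cdot1.12^9\sum_{l\ge0}\frac{2.09^{3l+2}}{86^{l+1}}<\frac12.\qquad∎$$

Now put $z=e^{\pi i\tau}$, $\theta_2=\sum_{n\in\mathbb Z}z^{(n+1/2)^2}$ and $\theta_4=\sum_{n\in\mathbb Z}(-1)^nz^{n^2}$. Define
$$\mathcal G=(-1)^{s+1}(\theta_2\theta_4)^{4s}=\sum_{n\ge s}(-1)^{n+1}g_nz^n.$$
Here $g_n$ counts the vectors of squared length $n$ in $(\mathbb Z+\frac12)^{4s}\times\mathbb Z^{4s}$. By the four-square theorem, $g_n>0$ for all $n\ge s$. The standard bound for sums of $d\ge5$ squares gives $g_n=O(n^{k-1})$.

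For small $\varepsilon>0$, consider
$$\Theta=\mathcal E+\varepsilon\mathcal G=1+\sum_{n\ge2m+2}\alpha_nz^n.$$
By (13) and Lemma 11, $\alpha_n\ge0$ for all $n$, and $\alpha_n>0$ for every $n\ge s$. The theta transformation laws give $\Theta(-1/\tau)=\tau^k\Theta(\tau)$.

Let $\mu$ be $\delta_0$ plus the uniform measures of mass $\alpha_n$ on the spheres $|x|^2=n$. The functional equation says that $\mu$ and $\hat\mu$ agree on centered Gaussians. These span a dense subspace of the radial Schwartz functions, so $\hat\mu=\mu$. This is the summation formula used in [CT].

Suppose that $r^2\le2m+2$. Then Lemma 5 applies to $f$ and $\mu$ with $\rho=1$. It shows that (1) holds and that $F$ and $\tilde F$ have double zeros at all large integers. Theorem 6 gives $f=0$, a contradiction.

This proves Theorem 3, and with it Theorem 1. ∎
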